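\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}

\begin{document}
\title{\bf Finite Block Structure in Endogenous Network Formation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When links are complements, large networks formed by agents who value \textit{motifs} are described by stochastic block models. I remove the sign restriction on motif values. For undirected networks, and for directed networks with a positive value of reciprocity, the limiting variational problem is solved by a model with finitely many blocks, for any Lipschitz neighborhood utility. With polynomial utilities every solution has this form, and a bounded region of parameters contains finitely many phases. In particular, every optimal graphon of every undirected exponential random graph model is a step function. The reciprocity threshold is sharp: at or below zero, a continuum of blocks can be necessary.
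\end{abstract}

\section{Introduction}
A model of network formation is useful for large populations only if its outcome can be summarized by a few numbers. \citet{B25a} proposes such a summary for agents who value small structures, called motifs, and the composition of their neighborhoods. The main theorem of that paper (its Theorem 1) assumes that every motif with more than one link has positive value and that neighborhood utilities are concave and homogeneous. It concludes that the network approaches a stochastic block model with one block per type of agent.

The sign restriction excludes congestion, competition and aversion to closed groups. Under such incentives, identical agents may divide into groups that behave differently, so one block per type is too much to expect. The question is whether finitely many blocks are enough. This is the version for Gibbs measures of the \textit{multipodality conjecture} of \citet{RRS14}.

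The main result of this paper, Theorem \ref{thm:main}, is that they are enough. It allows motif values of either sign that depend on types, and it needs neither concavity nor homogeneity. It covers all undirected models, and directed models in which reciprocity has a positive value, however small. With polynomial utilities it applies to every maximizer at every parameter value. Without that value of reciprocity the conclusion can fail (Proposition \ref{prop:sharp}).

The second result concerns when one block per type suffices. Theorem 1 of \citet{B25a} needs two corrections: it can fail when a motif contains a mutual link, and when the neighborhood utility is nonlinear. I give an example of each failure. Theorem \ref{thm:comp} then proves a corrected formula for all models in which links are complements.

The last result, Theorem \ref{thm:fixed}, carries the argument over to networks with prescribed motif densities, the original setting of the conjecture.

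\subsection{Related Literature}
\citet{CD13}, building on \citet{CV11}, reduced dense exponential random graph models (ERGMs) to a variational problem. They showed that its solutions are constant when the interaction coefficients are nonnegative or small, and need not be constant otherwise. \citet{M17} brought this approach to strategic network formation, and \citet{B25a,B25b} introduced the motif and neighborhood utilities used here. \citet{Mag26} treats the edge--triangle model with type-dependent nonnegative triangle coefficients, and \citet{BDGZ26} study constant solutions for colored edges. For general signs, \citet{EG18} approximate ERGMs by mixtures of block models, with a number of blocks that depends on the accuracy.

With prescribed densities, \citet{KRRS17} proved multipodality for edges and $k$-stars. Other results treat particular regions of parameters \citep{NRS24,LIKNY26}. The closest general statement is in a preprint of \citet{ARW26}. It announces step-function optimizers for almost every vector of prescribed densities, under an independence hypothesis, and uses an isolation hypothesis to reach all optimizers. It overlaps with the second part of Theorem \ref{thm:fixed}, and I do not use it. An almost-everywhere statement does not give Theorem \ref{thm:main}, because the densities selected by an ERGM can lie in a null set, as they do for positive coefficients.

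The proof borrows several tools. Varying the weights of vertices is standard in extremal graph theory \citep{R07}. The continuation of positive semidefinite analytic kernels goes back to Kre\u{\i}n and to \citet{C53}. Lemma \ref{lem:wronskian} is a version of the Wronskian method of Bloch and \citet{C28}. The final step uses a transcendence theorem of \citet{A71}. Theorem \ref{thm:comp} combines the lattice argument of \citet{T78} with a coupling of the kind used by \citet{GRST21}.

\section{Network Formation with Motifs}

\subsection{Incentives}
There are $N$ agents with types $\theta_i$ in a finite set $\Theta$. The share of type $\theta$ converges to $w_\theta>0$. A network $g$ is a set of ordered pairs $ij$ with $i\ne j$. In the \textit{undirected} model, only networks with $ij\in g\iff ji\in g$ are allowed.

A motif $m$ is a network on $n_m$ nodes, each labeled with a type. Its density $b^N(m,g)$ is $N^{-n_m}$ times the number of injective maps from its nodes to the agents that preserve types and send links to links. A motif that ignores types is a sum of labeled motifs. The neighborhood of agent $i$ is the vector $z_i$ with entries $z_{i,\theta}=N^{-1}\#\{j:\theta_j=\theta,\ ij\in g\}$. Given finitely many motifs with values $a_m\in\R$, and neighborhood utilities $u_\theta$, define
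\begin{align}
\Phi^N(g)=N^2\sum_m a_m b^N(m,g)+N\sum_i u_{\theta_i}(z_i),\qquad
\zeta^N=\frac1{N^2}\log\sum_g e^{\Phi^N(g)}.
\end{align}
I study the Gibbs measure $\pi^N(g)\propto e^{\Phi^N(g)}$. It is the long-run distribution of the process in which agents revise links subject to logistic shocks \citep[Proposition 1]{B25a}. For $u$ homogeneous of degree one, $\Phi^N$ is the potential of that paper. For $u=0$, $\pi^N$ is a general ERGM. The following assumption is maintained throughout.

\begin{assumption}\label{A:u}
Either every $u_\theta$ is Lipschitz on $[0,1]^\Theta$, or every $u_\theta$ is the sum of a linear function and a continuous, nondecreasing, concave function on $\R_+^\Theta$.
\end{assumption}

The second alternative contains all continuous utilities allowed by \citet{B25a}.

\subsection{The limiting problem}
The two links between a pair of agents can be correlated, so the limit must record their joint state \citep{DJ08}. Let $\cS=\{00,10,01,11\}$ in the directed model and $\cS=\{00,11\}$ in the undirected one. For $s=s_1s_2$, write $\bar s=s_2s_1$.

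\begin{definition}
A \textit{kernel} consists of a standard probability space $(\Omega,\mu)$, a type map $\theta:\Omega\to\Theta$ with law $\mathbf w$, and a measurable map $p:\Omega^2\to\Delta(\cS)$ with $p_s(x,y)=p_{\bar s}(y,x)$. It is a \textit{block model} if $p$ is almost everywhere constant on products of cells of a finite partition that refines the types.
\end{definition}

The probability of a link from $x$ to $y$ is $h=p_{10}+p_{11}$, with $p_{10}=0$ in the undirected model. Put $z_\theta(x)=\int_{\theta(y)=\theta}h(x,y)\,d\mu(y)$. Let $b(m,p)$ be the probability that $n_m$ independent points of $\Omega$, with pair states drawn independently from $p$, have the types and contain the links of $m$. With $H$ denoting Shannon entropy, define
\begin{align}
F(p)=\underbrace{\sum_m a_m b(m,p)}_{T(p)}+\underbrace{\int u_{\theta(x)}(z(x))\,d\mu}_{U(p)}+\underbrace{\frac12\iint H(p(x,y))\,d\mu\,d\mu}_{\Ent(p)}.
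\end{align}
Kernels are compared in the cut distance, and those at distance zero are identified (Appendix \ref{app:limits}). The next statement is the usual variational principle.

\begin{proposition}\label{prop:var}
The scaled partition function $\zeta^N$ converges to $\zeta=\max_pF(p)$. For every $\epsilon>0$ there is $c>0$ such that, for large $N$, the network is within $\epsilon$ of a maximizer with $\pi^N$-probability at least $1-e^{-cN^2}$.
\end{proposition}

Theorem 1 of \citet{B25a} asserts that $\zeta$ can be computed from kernels that depend only on types and make opposite links independent. Both of the following examples satisfy its hypotheses.

\begin{example}\label{ex:mutual}
Take one type and $u=0$. Give value $-a$ to the single link and $a>0$ to the mutual link $\{12,21\}$. Pairs of agents are then independent, as in \citet{YZ16}, and $\zeta=\frac12\log(2+2e^{-a})\ge\frac12\log2$. The asserted value is $\max_\rho[H(\rho)-a\rho(1-\rho)]$, which tends to $0$ as $a\to\infty$.
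\end{example}

\begin{example}\label{ex:concave}
Take two types of equal size, give value $a$ to the directed 3-cycle regardless of types, and let both types have utility
\[
u(z)=3a\,(2z_2-|2z_1-z_2|)=3a\,(z_2-2z_1+2\min\{2z_1,z_2\}).
\]
With $z^*=(\frac14,\frac12)$, we have $u(z)\le3a-3a\|z-z^*\|_1$ on $[0,\frac12]^2$. The cycle density is 3-Lipschitz in $\|h\|_{L^1}$. Hence any kernel that depends only on types has $F\le3a+(\frac34)^3a+\log2$.

Now start from the type-based kernel with $z=z^*$. Split type 1 into halves, and let two agents of type 1 be linked exactly when they are in the same half. This preserves $z$ and raises the cycle density from $(\frac34)^3$ by $\frac1{64}$. For $a>64\log2$, no maximizer depends only on types. The clustering is similar to that found by \citet{LZ15}.
\end{example}

\section{Large Dense Networks}

\subsection{Arbitrary motif values}
Example \ref{ex:concave} shows that blocks can emerge that are not visible in agents' types. The next assumption ensures that finitely many suffice.

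\begin{assumption}\label{A:r}
One of the following holds.
\begin{itemize}
\item The model is undirected.
\item The model is directed. For each $\theta$, the motif $\{12,21\}$ with both nodes of type $\theta$ has value $r_\theta/2>0$. No other motif contains a mutual link between nodes of the same type.
\end{itemize}
\end{assumption}

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{A:r} holds, with motif values otherwise arbitrary.
\begin{enumerate}
\item The maximum of $F$ is attained by a block model. In particular, if the maximizer is unique, the network converges in probability to a stochastic block model with finitely many blocks.
\item If the $u_\theta$ are polynomials, every maximizer of $F$ is a block model.
\item Fix $\mathbf w$, the motifs and the degrees of the polynomials $u_\theta$. On any compact set of coefficients satisfying Assumption \ref{A:r}, there is a common bound on the number of blocks of all maximizers.
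\end{enumerate}
\end{theorem}

The bound in the third statement must depend on the compact set. The edge--triangle model approaches complete multipartite graphs with arbitrarily many parts as its parameters diverge \citep{YRF16}.

To see why the theorem holds, let $L(x,y)$ be the logarithm of the partition function of a single pair of agents. Shifting population among the kinds of agents present at a maximizer cannot raise $F$. This forces $-L$ to be positive semidefinite, up to a term that is polynomial in the agents' linking probabilities. If there were infinitely many kinds of agents, they would lie on a complex analytic family. Positive semidefiniteness prevents singularities on this family as long as the pair partition function stays positive at complex conjugate points, and Assumption \ref{A:r} guarantees this. The maximum principle then shows that the family is degenerate.

The reduction to finitely many blocks also limits how complicated phase transitions can be.

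\begin{corollary}\label{cor:phases}
In the setting of the third statement, any compact box of coefficients satisfying Assumption \ref{A:r} is a finite union of connected real-analytic manifolds, on each of which $\zeta$ is real-analytic.
\end{corollary}

\subsection{The role of reciprocity}
Directed links allow agents to form a hierarchy, in which links tend to run from higher to lower ranks. Without a positive value of reciprocity, the ranks can fill an interval.

\begin{proposition}\label{prop:sharp}
For every $r\le0$ there is a directed model with two types, smooth neighborhood utilities and motifs on at most three nodes for which no maximizer of $F$ is a block model. Its only motif with a mutual link is $\{12,21\}$ on type 1, with value $r/2$.
\end{proposition}

\subsection{Complementary links}
Let $\mathcal K_\Theta$ be the finite-dimensional set of kernels on $(\Omega,\mu)=(\Theta,\mathbf w)$. These have one block per type. The next result does not need Assumption \ref{A:r}.

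\begin{theorem}\label{thm:comp}
In the directed model, suppose that $a_m\ge0$ for every motif with more than one link, and that
\begin{align}\label{eq:incr}
u_\theta(z+z'+z'')+u_\theta(z)\ge u_\theta(z+z')+u_\theta(z+z'')
\end{align}
whenever $z,z',z''\ge0$ and $z+z'+z''\le\mathbf w$. Then $\zeta=\max_{\psi\in\mathcal K_\Theta}F(\psi)$. If this finite-dimensional problem has a unique solution, the network converges to it in probability.
\end{theorem}

If no motif contains a mutual link, maximizing entropy makes opposite links independent, and the formula of \citet{B25a} is recovered. In general the joint law of the two links is needed, by Example \ref{ex:mutual}. Condition \eqref{eq:incr} holds for linear utilities. By Example \ref{ex:concave}, it cannot be replaced by concavity.

\subsection{Prescribed densities}
Consider undirected networks with one type, and maximize $\Ent$ subject to prescribed values of finitely many motif densities. The solutions describe the typical graphs with those densities \citep{RS26}. Call a solution \textit{regular} if $0<h<1$ almost everywhere and the gradients of the constraints with respect to $h$ are linearly independent.

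\begin{theorem}\label{thm:fixed}
Every regular solution is a block model. If the constraints are the edge density $e\in(0,1)$ and the density $t$ of one other graph, then for every $e$ and almost every feasible $t$, all solutions are block models.
\end{theorem}

\section{Discussion}
Complementarity between links determines whether observable types describe a large network. It is not needed for the network to have a finite description. Under Assumption \ref{A:r}, negative motif values only cause types to divide into finitely many groups.

Three questions remain. First, the bound on the number of blocks comes from a compactness argument and is not explicit. Second, the utility in Proposition \ref{prop:sharp} is not a polynomial. I do not know whether a directed model violating Assumption \ref{A:r} can need infinitely many blocks when utilities are polynomial, or when they satisfy the hypotheses of \citet{B25a}. Third, Theorem \ref{thm:fixed} says nothing about solutions that are not regular.

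\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\begin{center}\Large\textbf{Appendix}\end{center}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}
Real Hilbert spaces are complexified when needed. I write $(\cdot,\cdot)$ for the \textit{bilinear} extension of the inner product, so that $\|v\|^2=(v,\bar v)$. The constant $C$ may change from line to line.

\subsubsection{Optimality conditions}
Choose $d\ge2$ so that every motif has at most $d+1$ nodes. Since $\sum_sp_s=1$, we can write
\[
T(p)=\int\sum_{\mathbf s}c(\theta(x_0),\dots,\theta(x_d);\mathbf s)\prod_{0\le i<j\le d}p_{s_{ij}}(x_i,x_j)\,d\mu^{d+1},
\]
with $c$ invariant under relabeling the nodes. Fix $x_0=x$, $x_1=y$ and $s_{01}=s$, delete the factor $p_{s_{01}}$, and multiply by $d(d+1)$. Call the result $G_s(x,y)$. The derivative of $T$ in a direction $D$ is then $\frac12\iint\sum_sG_sD_s$.

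The \textit{row} of $x$ is $f_x=(p_s(x,\cdot))_s\in L^2(\mu)^\cS$. Given a bounded map $\beta:\Omega\to\R^k$, define the Hilbert space vector
\begin{align}\label{eq:n}
n_x=e_{\theta(x)}\otimes\big(f_x^{\otimes d},\beta(x)\big).
\end{align}
Summing over states and integrating removes one tensor factor. Thus $e_{\theta(x)}\otimes f_x^{\otimes j}$ is a bounded linear function of $n_x$ for $0\le j\le d$, and $G_s$ is a bounded bilinear form in $(n_x,n_y)$.

\begin{lemma}\label{lem:opt}
Let $p$ be a maximizer. We may take $\Omega$ compact metric, $\mu$ of full support, and $\theta$, $p$ and a suitable $\beta$ continuous, so that the following hold. There are bounded operators $A_s$, with $A_{00}=0$ and $A_s^*=A_{\bar s}$, such that
\begin{align}\label{eq:EL}
p_s=e^{K_s-L},\qquad K_s(x,y)=(A_sn_x,n_y),\qquad L=\log\sum_se^{K_s}.
\end{align}
The kernel $C(n_x,n_y)-L(x,y)$ is positive semidefinite for some $C$. If $u=0$, then $K_s=G_s-G_{00}$. In the directed case, $p_{00}p_{11}=e^{r_\theta}p_{10}p_{01}$ on pairs of type $\theta$.
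\end{lemma}

\begin{proof}
\textit{Lower bound.} Suppose $u$ is Lipschitz. On the set where $\min_sp_s<\delta$, move $p$ toward the uniform distribution. Pointwise, $H$ increases at rate at least $\frac14\log(1/\delta)-\log4$, while $T+U$ decreases at a bounded rate per unit of measure. So this set is null for small $\delta$. Under the second alternative of Assumption \ref{A:u}, first move $p$ toward state $11$ on $\{p_{11}<\delta\}$, which cannot lower the concave part of $u$. This bounds $p_{11}$, and hence $z$, away from zero. There $u$ is Lipschitz, and the previous argument applies.

\textit{First variation.} For bounded $\delta:\Omega\to\R^\Theta$, define a perturbation $D[\delta]$. In the directed case, put $D_{10}(x,y)=D_{01}(y,x)=\delta_{\theta(y)}(x)/w_{\theta(y)}$ and $D_{11}=0$. In the undirected case, put
\[
D_{11}(x,y)=\frac{\delta_{\theta(y)}(x)}{w_{\theta(y)}}+\frac{\delta_{\theta(x)}(y)}{w_{\theta(x)}}-\frac{E_{\theta(x)\theta(y)}}{w_{\theta(x)}w_{\theta(y)}},
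\qquad E_{\theta\theta'}=\int_{\theta(x)=\theta}\delta_{\theta'}\,d\mu.
\]
In both cases $D_{00}$ makes the entries sum to zero. This perturbation changes $z$ by exactly $\delta$, provided that $E$ is symmetric in the undirected case. Symmetry holds whenever $\delta$ is the change caused by some perturbation.

If a bounded perturbation $D$ changes $z$ by $\delta$, then $D-D[\delta]$ preserves $U$. So the derivatives of $T+\Ent$ along $D$ and $D[\delta]$ agree. By the formulas above, the latter equals $-\int\beta\cdot\delta\,d\mu$ for a bounded $\beta$, which can be taken to be zero if $u=0$. Hence $p$ is a stationary point of $\mathcal L=T+\Ent+\int\beta\cdot z\,d\mu$. This gives $p_s=e^{K_s-L}$ with
\[
K_s(x,y)=G_s(x,y)+s_1\beta_{\theta(y)}(x)+s_2\beta_{\theta(x)}(y).
\]
Assumption \ref{A:r} gives $K_{00}+K_{11}-K_{10}-K_{01}=r_\theta$ on pairs of type $\theta$.

\textit{Second variation.} Let $\phi$ be bounded and orthogonal to the finitely many functions $1_{\{\theta(x)=\theta\}}$ and $1_{\{\theta(x)=\theta\}}z_{\theta'}(x)$. Put $\mu_\epsilon=(1+\epsilon\phi)\mu$ and $\nu=\|\int n_x\phi(x)\,d\mu\|$. The reweighting preserves $\mathbf w$ and changes $z$ by $\epsilon\delta$, where
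\[
\delta_\theta(x)=\int_{\theta(y)=\theta}h(x,y)\phi(y)\,d\mu(y),\qquad\|\delta\|_2\le C\nu.
\]
In the undirected case, the matrix $E$ computed with $\mu_\epsilon$ has entries $\epsilon\iint_{\theta\times\theta'}h(x,y)\phi(x)\phi(y)$, so it is symmetric. Subtracting $\epsilon D[\delta]$, computed with $\mu_\epsilon$, therefore restores $z$. We obtain $p_\epsilon=p+\epsilon D+O(\epsilon^2)$ with $\|D\|_2\le C\nu$.

Since $z$ is unchanged, $F-\mathcal L$ is affine in $\epsilon$ along $(\mu_\epsilon,p_\epsilon)$. So the coefficient of $\epsilon^2$ in $\mathcal L$ is nonpositive. It has four kinds of terms.
\begin{itemize}
\item Terms with two factors $\phi$ add up to $\frac12\iint\phi\phi\,[\sum_sp_sK_s+H(p)]=\frac12\iint\phi\phi\,L$.
\item Terms with $\phi$ at an endpoint of the perturbed pair cancel, because $K_s-\log p_s$ does not depend on $s$. So does the contribution of the $O(\epsilon^2)$ part of $p_\epsilon$.
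\item Terms with $\phi$ at a third node are $O(\nu\|D\|_2)$.
\item Terms with two factors $D$ are $O(\|D\|_2^2)$.
\end{itemize}
Thus $\iint\phi\phi\,L\le C\nu^2$.

To remove the orthogonality conditions, let $\phi_1,\dots,\phi_j$ be an orthonormal basis of the span of the functions above. Append the bounded functions $\phi_i$ and $\int L(\cdot,y)\phi_i(y)\,d\mu(y)$ to $\beta$. Splitting a general $\phi$ into its projection on this span and the remainder gives the same inequality with the enlarged $n_x$. Subtracting $K_{00}$ from $L$ and from every $K_s$ only changes $C$.

\textit{Compactness.} By \eqref{eq:EL}, $f_x$ is obtained from the bounded vector $n_x$ by a Hilbert--Schmidt operator followed by a Lipschitz map. So the law of $n_x$ has compact support. Take this support as $\Omega$. Equations \eqref{eq:n} and \eqref{eq:EL} extend to it by continuity, and the integral inequality becomes positive semidefiniteness.
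\end{proof}

\subsubsection{Two analytic lemmas}
The \textit{Zariski closure} of a subset of a complex Hilbert space is the common zero set of the entire functions that vanish on it. Entire identities pass to the closure. So do identities in two points that are entire, or conjugate-entire, in each point separately.

\begin{lemma}\label{lem:finite}
Let $X$ be Zariski closed and $x_0\in X$. Let $\kappa$ be a Hilbert-valued holomorphic map near $x_0$ with compact derivative at $x_0$. Suppose that, for $x,x'\in X$ near $x_0$, $(x,\bar x')$ is a holomorphic function of finitely many bounded sesquilinear forms evaluated at $(\kappa(x),\kappa(x'))$. Then, near $x_0$, $X$ is an analytic subset of a finite-dimensional complex manifold.
\end{lemma}

\begin{proof}
Write $\langle\cdot,\cdot\rangle$ for Hermitian products and $\kappa_0=\kappa(x_0)$. For each form,
\[
\langle B\kappa,\kappa'\rangle-\langle B\kappa_0,\kappa_0\rangle=\langle\tau_1(\kappa),\tau_2(\kappa')\rangle,
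\]
where $\tau_1=(\delta^{-1/2}B(\kappa-\kappa_0),\delta^{1/2}B\kappa_0)$ and $\tau_2=(\delta^{1/2}\kappa',\delta^{-1/2}(\kappa'-\kappa_0))$. Both have norm $O(\delta^{1/2})$ on the $\delta$-ball around $\kappa_0$. Expand the holomorphic function in a power series, and represent products by tensor products and sums by direct sums. For small $\delta$ this gives holomorphic maps $\sigma_1,\sigma_2$ with $\langle x,x'\rangle=\langle\sigma_1(\kappa(x)),\sigma_2(\kappa(x'))\rangle$ on $X$ near $x_0$.

With $\sigma=(\sigma_1,\sigma_2)$, it follows that $\|\sum c_ix_i\|\le\|\sum c_i\sigma(\kappa(x_i))\|$ for finite sums of such points. So there is a linear contraction $S$ with $x=S\sigma(\kappa(x))$ on $X$ near $x_0$. The derivative of this equation is the identity minus a compact operator. By the implicit function theorem, its solutions near $x_0$ lie in a finite-dimensional submanifold, inside which $X$ is cut out by holomorphic functions.
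\end{proof}

I will use resolution of singularities in this form: a finite-dimensional analytic set is the image of a complex manifold under a proper holomorphic map \citep{BM97}. I will also use the standard fact that each of its non-isolated points is the center of a nonconstant holomorphic disc in the set.

\begin{lemma}\label{lem:wronskian}
Let $\lambda_0=0,\lambda_1,\dots,\lambda_n$ be holomorphic on the unit ball of $\C^j$ and vanish at $0$. Fix a connected graph on $\{0,\dots,n\}$. For each edge $il$, let $W_{il}$ and $W_{li}$ be fixed polynomials in the derivatives of the $\lambda$'s, and suppose that
\begin{align}\label{eq:W}
e^{\lambda_i}\,W_{li}\,W_{il}(0)=e^{\lambda_l}\,W_{il}\,W_{li}(0).
\end{align}
Put $M=\max_i\sup_{|\omega|\le3/4}|\lambda_i(\omega)|$. Then the product of all the numbers $|W_{il}(0)|$ is at most $Ce^{-M/C}$, where $C$ depends only on $j$, the graph and the polynomials.
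\end{lemma}

\begin{proof}
Let $\varrho=\min|W_{il}(0)|$, which we may assume positive, and $E=1+\log^+(1/\varrho)$. Let $M(\rho)$ be the analogue of $M$ at radius $\rho$. Take $\frac34\le\rho<\rho'\le\frac78$ and $\delta=\rho'-\rho$. On the sphere of radius $\rho+\delta/2$, Cauchy's estimates give
\[
\log|W/W(0)|\le Z:=C\big[E+\log(1+M(\rho'))+\log(1/\delta)\big]
\]
for each $W$. The left side has nonnegative mean by subharmonicity, so its absolute value has mean at most $2Z$. By \eqref{eq:W} and connectedness, each $|\operatorname{Re}\lambda_i|$ has mean at most $CZ$. The Schwarz integral formula for the ball gives $M(\rho)\le C\delta^{-C}Z$. Using $\log(1+M)\le\sqrt M$ and Young's inequality,
\[
M(\rho)\le\tfrac12M(\rho')+C\delta^{-C}E.
\]
Iterate along $\rho_i=(7-\tau^i)/8$, with $\tau<1$ and $\tau^C>\frac12$. This gives $M\le CE$. Cauchy's estimates also give $|W(0)|\le C(1+M)^C$ for every $W$. Together these imply $\varrho\le Ce^{-M/C}$, and the product is at most $C\varrho(1+M)^C$.
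\end{proof}

\subsubsection{Product form}
The next proposition is the core of the proof.

\begin{proposition}\label{prop:product}
Let $p$ satisfy the conclusions of Lemma \ref{lem:opt}, with $r_\theta>0$ in the directed case. There are a finite Borel partition $(\Omega_b)$ refining the types and points $x_b\in\Omega$ such that
\begin{align}\label{eq:product}
p_s(x,y)=\frac{p_s(x,x_b)\,p_s(x_a,y)}{p_s(x_a,x_b)}\qquad\text{for all }x\in\Omega_a,\ y\in\Omega_b,\ s\in\cS.
\end{align}
\end{proposition}

\begin{proof}
\textit{Step 1: charts.} Choose $C_0$ so that $(C_0-1)(n_x,n_y)-L$ is positive semidefinite. Let $\cH$ be the reproducing kernel Hilbert space of $Q=C_0(n_x,n_y)-L$, and put $v_x=Q(x,\cdot)$. There is a bounded operator $R$ with $Rv_x=n_x$. Define $J=C_0R^*R-I$ and $\Lambda_s=R^*A_sR-J$. Then
\[
\log p_s(x,y)=(\Lambda_sv_x,v_y),\qquad\Lambda_s^*=\Lambda_{\bar s}.
\]
Let $V_\theta$ be the Zariski closure of $\{v_x:\theta(x)=\theta\}$. It is invariant under conjugation. For $v\in V_\theta$ and $v'\in V_{\theta'}$,
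\begin{align}\label{eq:V}
\sum_s\exp(\Lambda_sv,v')=1,\qquad Rv=e_\theta\otimes\big(f(v)^{\otimes d},\beta(v)\big).
\end{align}
Here $f(v)_s(y)=\exp(\Lambda_sv,v_y)$, and $\beta(v)$ is the last component of $Rv$. The right side of the second identity is an entire map $\kappa(v)$. Its derivative is compact because $\{v_y\}$ is compact. Near any $v_x$, the first identity gives
\[
(v,\bar v')=C_0(Rv,R\bar v')-\log\sum_s\exp(A_sRv,R\bar v').
\]
By Lemma \ref{lem:finite}, $V_\theta$ is a finite-dimensional analytic set near each $v_x$.

Resolution of singularities and compactness now give finitely many holomorphic maps $\chi_b$, each from a unit ball $\B_b$ (possibly a point) into some $V_\theta$. They satisfy $\chi_b(0)=v_{x_b}$ for some $x_b\in\Omega$, and the sets $\chi_b(\frac12\overline\B_b)$ cover $\{v_x\}$. Let $(\Omega_b)$ be a Borel partition subordinate to this cover. Add the conjugate charts $\omega\mapsto\overline{\chi_b(\bar\omega)}$, with empty cells. Let $\cH_0$ be the closed span of all the vectors $\chi_b(\omega)-\chi_b(0)$. It is invariant under conjugation. Equation \eqref{eq:product} follows once we show that $(\Lambda_sv,v')=0$ for all $v,v'\in\cH_0$.

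Fix a chart $a$ and a unit vector $\omega_0$, and put $v(t)=\chi_a(t\omega_0)$. Restrict $t$ to a disc of radius at most $\frac34$ on which every $\exp(\Lambda_sv(t),v_{x_b})$ has positive real part. By the identity theorem, it suffices to prove that
\begin{align}\label{eq:goal}
(\Lambda_s(v(t)-v(0)),v')=0\qquad\text{for all such $t$, all $s$ and all }v'\in\cH_0.
\end{align}

\textit{Step 2: reduced coordinates.} Let $J_+$ and $J_-$ be the positive and negative parts of the compression of $J$ to $\cH_0$. Let $\hat A_s$ be the compression of $A_s$ to the closure of $R\cH_0$. In that space, let $P$ project onto the orthogonal complement of $\bigcap_s\ker\hat A_s$. For $v\in\cH_0$, put
\[
\xi[v]=\big(PRv,\ J_+^{1/2}v,\ J_-^{1/2}v\big).
\]
Let $\mathcal E$ be the product of the closed ranges of these three maps. Write its elements as $\xi=(\xi_0,\xi_+,\xi_-)$, and put $\eta=(\xi_0,\xi_+)$. Define
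\[
B_s(\xi,\xi')=(\hat A_s\xi_0,\xi_0')-(\xi_+,\xi_+')+(\xi_-,\xi_-').
\]
These objects have three properties.
\begin{itemize}
\item[(a)] $B_s(\xi[v],\xi[v'])=(\Lambda_sv,v')$.
\item[(b)] If $B_s(\xi,\xi[v'])=0$ for all $s$ and all $v'\in\cH_0$, then $\xi=0$. Indeed, $s=00$ gives $J_+^{1/2}\xi_+=J_-^{1/2}\xi_-$, so $\xi_\pm=0$. Then $\hat A_s\xi_0=0$ for all $s$, so $\xi_0=0$.
\item[(c)] The $\eta$-part of $\xi[v]$ is a bounded linear function of $Rv$. Indeed, $(t-1)_+\le t$ for $t\ge0$, so $\|J_+^{1/2}v\|^2\le C_0\|Rv\|^2$.
\end{itemize}
Put
\[
\xi(t)=\xi[v(t)-v(0)],\qquad\alpha_s(t)=\exp(\Lambda_sv(t),v(0)),\qquad c_s=\alpha_s(0)=c_{\bar s}>0.
\]
Let $Y\subset\mathcal E\times\C^\cS$ be the Zariski closure of the curve $(\xi(t),\alpha(t))$. I will show that this curve is constant, which gives \eqref{eq:goal} by (a).

\textit{Step 3: identities on $Y$.} For $v'\in\cH_0$, let $\lambda_s(\xi;v')=B_s(\xi,\xi[v'])+(\Lambda_sv(0),v')$. At $\xi=\xi(t)$ this equals $(\Lambda_sv(t),v')$. Define
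\[
\lambda_{s,b}(\xi;\omega)=\lambda_s(\xi;\chi_b(\omega)-\chi_b(0)),\qquad q_{s,b}=e^{\lambda_{s,b}},\qquad
M(\xi)=\max_{s,b}\sup_{|\omega|\le3/4}|\lambda_{s,b}(\xi;\omega)|.
\]
By \eqref{eq:V}, the following hold on the curve, and hence for all $(\xi,\alpha),(\xi',\alpha')\in Y$:
\begin{gather}
\sum_s\alpha_s\,q_{s,a}(\xi;\omega)=1,\qquad\text{and in particular}\quad\sum_s\alpha_s=1,\label{eq:Y1}\\
\sum_sc_s^{-1}\alpha_s\,\overline{\alpha'_{\bar s}}\,\exp B_s(\xi,\bar\xi')=1.\label{eq:Y2}
\end{gather}
In the directed case, let $r=r_{\theta(x_a)}$. The form $\Lambda_{00}+\Lambda_{11}-\Lambda_{10}-\Lambda_{01}$ equals $r$ on $V_{\theta(x_a)}\times V_{\theta(x_a)}$. So on $Y$,
\begin{align}\label{eq:Y3}
\alpha_{00}\alpha_{11}=e^r\alpha_{10}\alpha_{01},\qquad(B_{00}+B_{11}-B_{10}-B_{01})(\xi,\bar\xi')=0.
\end{align}
Let $P_s$ be the terms of \eqref{eq:Y2} when the two points coincide. Then $P_{00},P_{11}\ge0$. In the undirected case they sum to one. In the directed case $P_{01}=\overline{P_{10}}$, and \eqref{eq:Y3} gives $|P_{10}|^2=e^{-r}P_{00}P_{11}$. Hence $1\ge(1-e^{-r/2})(P_{00}+P_{11})$. In both cases,
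\begin{align}\label{eq:diag}
|\alpha_s|^2\exp B_s(\xi,\bar\xi)\le C\qquad\text{on $Y$, for }s\in\{00,11\}.
\end{align}
This is the only use of $r>0$.

\textit{Step 4: a function that vanishes at infinity.} I construct three kinds of entire functions of $\xi$, none identically zero on the curve.

(i) Fix $b$ and $t$. The functions $q_*=1$ and $q_s=q_{s,b}(\xi(t);\cdot)$ on $\B_b$ satisfy
\[
\sum_s\exp(\Lambda_sv(t),v_{x_b})\,q_s=q_*.
\]
Call a minimal linearly dependent subfamily a \textit{circuit}, and join two indices if they share a circuit. This graph is connected. To see why, note that every linear relation is a sum of relations supported on circuits. A component not containing $*$ would therefore give a vanishing subsum, whereas each term has positive real part at $\omega=0$.

For a circuit with $k$ members, choose $k-1$ multi-indices $\gamma$ such that the matrix $(\partial^\gamma q_l/q_l)$ has rank $k-1$ at $0$. This is possible because the members span a space of dimension $k-1$. Let $W_l$ be the minor that omits column $l$. It is a polynomial in derivatives of the $\lambda_{s,b}$. If $\sum_l\gamma'_lq_l=0$ is the relation of the circuit, then $(\gamma'_lq_l(\omega))_l$ lies in the kernel of the matrix at $\omega$. It is therefore proportional to the vector of signed minors wherever the rank is full. All $\gamma'_l$ are nonzero, so all $W_l(0)$ are nonzero. Comparing $\omega$ with $0$ gives
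\[
q_i\,W_l\,W_i(0)=q_l\,W_i\,W_l(0).
\]
There are countably many choices of circuits and multi-indices, so one choice works for uncountably many $t$. For that choice, the last identities hold for all $t$, and hence on $Y$. Let $\Gamma_0(\xi)$ be the product, over all charts, of the products in Lemma \ref{lem:wronskian}, taken without absolute values. That lemma gives $|\Gamma_0|\le Ce^{-M/C}$ on $Y$.

(ii) The row $f(v(t))$ is a linear combination of the finitely many functions
\[
y\mapsto e_s\,1_{\Omega_b}(y)\exp\lambda_s(\xi;v_y-v_{x_b})
\]
evaluated at $\xi=\xi(t)$. By \eqref{eq:V} and (c), $\eta(t)$ lies in the span of finitely many vectors $\psi_l(\xi(t))$. Each $\psi_l$ is either constant or a fixed bounded linear image of a tensor product of these functions. So $\psi_l$ is entire and $\|\psi_l\|\le Ce^{CM}$. Since $\{v_y\}$ is compact, $\psi_l$ has compact derivative and takes weakly convergent sequences to norm convergent ones.

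Keep a largest subfamily that is linearly independent at some $t$. Choose bounded linear functionals $\varphi_i$ such that $\Delta(\xi)=\det(\varphi_i(\psi_l(\xi)))$ is not identically zero on the curve; an empty determinant is $1$. Cramer's rule gives, on the curve and hence on $Y$,
\begin{align}\label{eq:cramer}
\Delta(\xi)\,\eta=\sum_l\Delta_l(\xi)\,\psi_l(\xi),
\end{align}
where $\Delta_l$ is $\Delta$ with column $l$ replaced by $(\varphi_i(\eta))_i$.

(iii) In the directed case, let $s\in\{10,01\}$. If $\alpha_{\bar s}(t)$ is constant, put $\Xi_s=1$. Otherwise choose $t_s$ with $\alpha_{\bar s}(t_s)\ne c_s$, and put $\Xi_s(\xi)=q_{s,a}(\xi;t_s\omega_0)-1$. Then $\Xi_s(0)=\alpha_{\bar s}(t_s)/c_s-1\ne0$. In the undirected case, put $\Xi_{10}=\Xi_{01}=1$.

Both $|\Delta|$ and $|\Xi_s|$ are at most $Ce^{CM}$. So for a large integer $k$, the function
\[
\Gamma=\Gamma_0^k\,\Delta\,\Xi_{10}\,\Xi_{01}
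\]
satisfies $|\Gamma|\le Ce^{-M}$ on $Y$. It is not identically zero on the curve.

\textit{Step 5: the set $Y_\epsilon=Y\cap\{|\Gamma|\ge\epsilon\}$ is compact.} On $Y_\epsilon$, $M$ is bounded. Each factor of $\Gamma$ is therefore bounded above, and so also bounded away from zero.

First, $\max(|\alpha_{00}|,|\alpha_{11}|)$ is bounded away from zero on $Y_\epsilon$. In the undirected case this follows from \eqref{eq:Y1}. In the directed case, suppose both entries tend to zero along a sequence. By \eqref{eq:Y1} and \eqref{eq:Y3}, along a subsequence $\alpha_s\to1$ and $\alpha_{\bar s}\to0$ for some $s\in\{10,01\}$. Then $\alpha_{\bar s}$ is not constant on the curve, and \eqref{eq:Y1} forces $\Xi_s\to0$, a contradiction. Now \eqref{eq:diag} bounds $B_{00}(\xi,\bar\xi)$ or $B_{11}(\xi,\bar\xi)$ from above. Hence
\begin{align}\label{eq:cone}
\|\xi\|\le C(1+\|\eta\|)\qquad\text{on }Y_\epsilon.
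\end{align}

Next, suppose $\|\xi\|\to\infty$ along a sequence in $Y_\epsilon$, and let $\hat\xi$ be a weak limit point of $\xi/\|\xi\|$. Since $M$ is bounded, $B_s(\hat\xi,\xi[\chi_b(\omega)-\chi_b(0)])$ vanishes for $|\omega|\le\frac34$, and hence for all $\omega$. By (b), $\hat\xi=0$. Thus $\varphi_i(\eta)=o(\|\xi\|)$, and \eqref{eq:cramer} gives $\|\eta\|=o(\|\xi\|)$. This contradicts \eqref{eq:cone}. So $\xi$ is bounded on $Y_\epsilon$. Then \eqref{eq:diag} bounds $\alpha_{00}$ and $\alpha_{11}$, and \eqref{eq:Y1} and \eqref{eq:Y3} bound the sum and product of the other entries. So $\alpha$ is bounded too.

Any sequence in $Y_\epsilon$ now has a subsequence along which $\alpha^i$ converges and $\xi^i$ converges weakly. By \eqref{eq:cramer}, $\eta^i$ converges in norm. Equation \eqref{eq:Y2} has the form
\begin{align}\label{eq:Z}
\exp\big(-(\xi_-,\bar\xi_-')\big)=\mathcal Z(\eta,\alpha;\eta',\alpha'),
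\end{align}
where $\mathcal Z$ is an entire function of finitely many bounded sesquilinear forms. Since the $\xi^i$ are bounded, $\operatorname{Re}(\xi_-^i,\bar\xi_-^l)=-\log|\mathcal Z|$ has a finite limit as $i,l\to\infty$, including along $i=l$. Therefore $\|\xi_-^i-\xi_-^l\|\to0$. As $Y_\epsilon$ is closed, it is compact.

\textit{Step 6: the maximum principle.} Near a point of $Y$ with $\Gamma\ne0$, apply Lemma \ref{lem:finite} with $\kappa=(\Delta^{-1}\sum_l\Delta_l\psi_l,\ \alpha)$. Its hypotheses hold by \eqref{eq:cramer} and \eqref{eq:Z}. So $Y$ is a finite-dimensional analytic set there.

Suppose the curve is not constant. Then $\Gamma$ is not identically zero on the closed set $Y^*$ of non-isolated points of $Y$. By Step 5, $|\Gamma|$ attains its maximum over $Y^*$ on a compact set. Choose a point of largest norm in that set. It is the center of a nonconstant holomorphic disc in $Y$, and this disc lies in $Y^*$. By the maximum modulus principle, $\Gamma$ is constant on the disc. So the norm on the disc is largest at the center. This is impossible for a nonconstant holomorphic map into a Hilbert space. The curve is therefore constant.
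\end{proof}

\subsubsection{Proof of the three statements}
\textit{First statement.} Take any maximizer. By \eqref{eq:product}, each $p_s$ and each $p_s\log p_s$ is a finite sum of products of a bounded function of $x$ and a bounded function of $y$. Keep $p$ fixed and vary $\mu$. Then $\mathbf w$, $T$, $\Ent$ and the function $z(\cdot)$ depend on $\mu$ only through the integrals of finitely many bounded functions. Add to this list the function $u_{\theta(x)}(z(x))$, with $z$ computed from the original $\mu$. By Carath\'eodory's theorem, some finitely supported probability measure has the same integrals. It defines a block model with the same value of $F$. The convergence claim follows from Proposition \ref{prop:var}.

For the other two statements, I use the following theorem of \citet{A71}. If $k_1,\dots,k_j\in\C[[t]]$, with $j\ge1$, are linearly independent over $\mathbb Q$ modulo constants, then $\C(k_1,\dots,k_j,e^{k_1},\dots,e^{k_j})$ has transcendence degree at least $j+1$ over $\C$.

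\begin{lemma}\label{lem:ax}
Let $\mathcal R:\C^n\to\C^n$ be a rational map. Every solution of $k=\mathcal R(e^{k_1},\dots,e^{k_n})$ at which $\mathcal R$ is regular is isolated.
\end{lemma}

\begin{proof}
Otherwise there is a nonconstant holomorphic disc of solutions. Choose a maximal set $k_1,\dots,k_j$ of coordinates that are independent over $\mathbb Q$ modulo constants along it. Then $j\ge1$, and every $e^{k_i}$ is algebraic over $\C(e^{k_1},\dots,e^{k_j})$. By the equation, so is every $k_i$. The transcendence degree is at most $j$, contrary to Ax's theorem.
\end{proof}

\textit{Second statement.} A polynomial utility makes $U$ a linear combination of densities of labeled out-stars. Absorbing it into $T$ preserves Assumption \ref{A:r}, so we may assume $u=0$. For $x\in\Omega_a$, put $k_{s,b}=K_s(x,x_b)$. By Lemma \ref{lem:opt}, this is a polynomial function of $f_x$. By \eqref{eq:product}, $f_x$ is a linear function of the numbers
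\[
p_s(x,x_b)=e^{k_{s,b}}\Big/\sum_{s'}e^{k_{s',b}}.
\]
So $k$ solves a system as in Lemma \ref{lem:ax} that depends only on $a$. Since $k$ is real and bounded, it takes finitely many values. There are thus finitely many rows, and $p$ is a block model.

\textit{Third statement.} Again let $u=0$. Suppose that maximizers $p^j$, for a convergent sequence of coefficients, have numbers of distinct rows tending to infinity. After passing to a subsequence and relabeling, they converge in cut norm to a kernel $p$ on $[0,1]$, with the same type map. The value $\zeta$ is continuous in the coefficients and $\Ent$ is upper semicontinuous. So $p$ is a maximizer, hence a block model with positive entries, and $\Ent(p^j)\to\Ent(p)$. Strong concavity of $H$ then gives $p^j\to p$ in $L^2$.

Fix a type. For $f\in L^2(\mu)^\cS$, let $K^j_s(f,y)$ be $G_s-G_{00}$ for $p^j$, with $f$ substituted for the row of $x$. Put
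\[
\mathcal T^j(f)_s(y)=e^{K_s^j(f,y)}\Big/\sum_{s'}e^{K^j_{s'}(f,y)},
\]
and define $\mathcal T$ in the same way from $p$. On bounded sets, the $K^j_s$ are uniformly Lipschitz from $L^2$ to $L^\infty$ and converge uniformly in $L^2$. Hence, on a fixed complex neighborhood of a large real ball, the $\mathcal T^j$ are holomorphic and converge uniformly to $\mathcal T$.

The map $\mathcal T$ takes values in the finite-dimensional space of functions that are constant on the blocks of $p$. By Lemma \ref{lem:ax}, its real fixed points are finite in number and isolated among its complex fixed points. The rows of $p^j$ are real fixed points of $\mathcal T^j$, so for large $j$ they all lie near these points.

Near each such point, the component of $f=\mathcal T^j(f)$ orthogonal to the block functions is a contraction, by Cauchy's estimates. Solving it leaves a finite-dimensional holomorphic equation. These equations converge uniformly to one with an isolated zero. By Rouch\'e's theorem in several variables, their number of solutions nearby is at most the multiplicity of that zero. So the number of rows is bounded, a contradiction. \qed

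\subsection{Proof of Corollary \ref{cor:phases}}
On the box, $\zeta$ is the maximum of $F$ over block models with a fixed number of blocks. It is therefore definable in the real field with exponentiation. By the analytic cell decomposition theorem of \citet{DM94}, the domain of any such function splits into finitely many analytic cells on which the function is analytic. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}
Let $w_1=w_2=\frac12$. Within type 1, give value $-r/2$ to the single link and $r/2$ to the mutual link. With nodes of types $(1,1,2)$, give value $2$ to $\{12,13\}$ and $-2$ to $\{12,23\}$. Put $\tau(x)=2z_2(x)$. The last two motifs contribute $\iint h(x,y)(\tau(x)-\tau(y))$, integrated over pairs of type 1. For such a pair, the maximum of motif value plus entropy is $\ell(\tau(x)-\tau(y))$, where
\[
\ell(k)=\log(2+2e^{-r/2}\cosh k).
\]
Let $\rho_*$ be uniform on $[\frac14,\frac34]$. Let $\tilde H$ be a smooth function that is at least the binary entropy $H$ on $[0,1]$ and equals it on $[\frac14,\frac34]$. Set $u_2=0$ and
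\[
u_1(z)=-\tfrac12\tilde H(2z_2)-\tfrac12\int\ell(2z_2-\tau')\,d\rho_*(\tau').
\]
Let $\rho$ be the law of $\tau$ among agents of type 1. The pairs that involve type 2 contribute entropy at most $\frac14\int H\,d\rho+\frac12\log2$. Hence
\[
F(p)\le\frac18\iint\ell(\tau-\tau')\,d(\rho-\rho_*)(\tau)\,d(\rho-\rho_*)(\tau')+C_*
\]
for a constant $C_*$. The value $C_*$ is attained. Take $\rho=\rho_*$, optimal states within type 1, and all other links independent, with probability $\tau(x)$ from $x$ of type 1 and $\frac12$ from type 2.

Since $r\le0$, we can write $e^{r/2}=\cos\gamma$. Put $\gamma_j=|\pi+\gamma+2\pi j|$ for $j\in\mathbb Z$. The Hadamard factorization of $\cosh k+\cos\gamma$ gives
\[
\ell(k)-\ell(0)=\sum_j\log\Big(1+\frac{k^2}{\gamma_j^2}\Big)=2\sum_j\int_0^\infty(1-\cos k\omega)\,e^{-\gamma_j\omega}\,\frac{d\omega}\omega.
\]
So the double integral is minus the integral of $|\hat\rho-\hat\rho_*|^2$ against a positive weight, where hats denote Fourier transforms. It is negative unless $\rho=\rho_*$. At every maximizer, $\tau$ therefore has a non-atomic law on type 1, which is impossible in a block model. \qed

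\subsection{Proof of Theorem \ref{thm:comp}}
Given two laws on $\{0,1\}^2$, couple them as $(X,Y)$ in two stages. First couple $X_1$ and $Y_1$ monotonically. Given both, couple the conditional laws of $X_2$ given $X_1$ and of $Y_2$ given $Y_1$ monotonically. At each stage, the maximum and minimum are a fixed permutation of the two variables. Conditioning reduces entropy, so
\[
H(X\vee Y)+H(X\wedge Y)\ge H(X_1)+H(Y_1)+H(X_2|X_1)+H(Y_2|Y_1)=H(X)+H(Y).
\]
Represent all kernels on $[0,1]$, with one interval per type. For kernels $p$ and $p'$, apply this coupling to each pair $x<y$, and call the resulting kernels $p^\vee$ and $p^\wedge$. The indicator of containing a motif is supermodular in the links, and modular for a single link. Moreover $z^\wedge\le z,z'$ and $z^\vee+z^\wedge=z+z'$. With \eqref{eq:incr}, this gives
\[
F(p^\vee)+F(p^\wedge)\ge F(p)+F(p').
\]
So if $p$ and $p'$ are maximizers, then $p^\vee$ and $p^\wedge$ are too.

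By compactness, choose a maximizer $p$ for which $\iint(h+p_{11})$ is largest. For any other maximizer $p'$, the kernel $p^\vee$ dominates both in $(h,p_{11})$. Therefore $p=p^\vee$, and $p$ dominates $p'$. Take $p'(x,y)=p(\sigma x,\sigma y)$, where $\sigma$ preserves each type interval and is weakly mixing on it. The two kernels have equal integrals, so $p=p'$. Since $\sigma\times\sigma$ is ergodic on each product of type intervals, $p$ depends only on types.

In the same way there is a smallest maximizer, and it depends only on types. If the finite-dimensional solution is unique, the largest and smallest maximizers coincide, and Proposition \ref{prop:var} gives convergence. \qed

\subsection{Proof of Theorem \ref{thm:fixed}}
Let $h$ be regular, with constraints on motifs $m_1,\dots,m_k$. Choose bounded symmetric directions $D_1,\dots,D_k$ on which the derivative of the constraints is invertible, supported where $h$ is bounded away from $0$ and $1$. The implicit function theorem gives multipliers $a_i$ such that $T+\Ent$, with $T=\sum_ia_ib(m_i,\cdot)$, is stationary in all bounded directions supported where $h$ is bounded away from $0$ and $1$. So \eqref{eq:EL} holds with $K_s=G_s-G_{00}$, and $h$ is itself bounded away from $0$ and $1$.

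Now reweight by $1+\epsilon\phi$, where $\phi$ is orthogonal to the constants and to the first variations of the constraints with respect to $\mu$. A combination of the $D_i$ of size $O(\epsilon^2)$ restores the constraints. Along this path $T$ is constant, so $T+\Ent$ is largest at $\epsilon=0$. The second variation in Lemma \ref{lem:opt} applies with $D=0$, and the rest of its proof is unchanged. Proposition \ref{prop:product} and the proof of the second statement of Theorem \ref{thm:main} show that $h$ is a block model.

For the second claim, fix $e$, and let $S(t)$ be the maximal entropy. Let $t_0$ be the density of the second graph in the constant kernel $e$, which is the only solution at $t_0$. Along $h_\epsilon=(1-\epsilon)h+\epsilon e$, the edge density is fixed, entropy is nondecreasing, and the second density $t_\epsilon$ moves continuously to $t_0$. So $S$ is monotone on each side of $t_0$, and hence differentiable almost everywhere.

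Let $h$ be a solution at a point of differentiability $t\ne t_0$. For small $\epsilon$,
\[
\Ent(h_\epsilon)-\Ent(h)\le C|t_\epsilon-t|=O(\epsilon).
\]
If $h\in\{0,1\}$ on a set of positive measure, the left side divided by $\epsilon$ tends to infinity, which is impossible. If the gradient of the second density is constant, then $t_\epsilon-t=O(\epsilon^2)$. But concavity makes the left side at least $\epsilon(\Ent(e)-\Ent(h))$, with a positive coefficient, which is again impossible. So $h$ is regular. \qed

\section{Graph Limits}\label{app:limits}
In this appendix the type shares of a kernel may vary. A network is viewed as a kernel on $\{1,\dots,N\}$, with state $00$ on the diagonal. Then $\Phi^N/N^2=T+U+O(1/N)$. The cut distance between two kernels is the infimum, over couplings of their probability spaces, of
\[
\Pr(\theta\ne\theta')+\sum_s\sup_{S,S'}\Big|\iint_{S\times S'}(p_s-p_s')\Big|.
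\]
I use the following standard facts. They appear in \citet{L12} for graphs. \citet{ADW23} treat directed kernels with finitely many states, in which the types of the two endpoints can be made part of the state.
\begin{itemize}
\item The space of kernels is compact, and motif densities are continuous on it.
\item Every kernel is within $\epsilon$ of its average over a partition that refines the types and has at most $k(\epsilon)$ cells.
\item Networks sampled from a kernel converge to it in probability.
\end{itemize}
In addition, $U$ is continuous, because the cut distance controls $z$ in $L^1$. The entropy is upper semicontinuous, as in \citet{CV11}, because it is the infimum over bounded $K$ of $\frac12\iint[\log\sum_se^{K_s}-\sum_sp_sK_s]$.

\begin{proof}[Proof of Proposition \ref{prop:var}]
The argument is that of \citet{CV11} and \citet{CD13}. For the lower bound, fix a kernel $p$. Draw each $x_i$ from $\mu$ conditioned on type $\theta_i$, and then draw the pair states independently from $p$. The resulting network $G$ converges to $p$, and its entropy is at least $N^2\Ent(p)-o(N^2)$. The Gibbs inequality $N^2\zeta^N\ge\mathbb E\Phi^N(G)+H(G)$ gives $\liminf\zeta^N\ge F(p)$.

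For the upper bound, let $\mathcal C$ be a closed set of kernels. Assign to each network in $\mathcal C$ a partition into at most $k(\epsilon)$ cells and the corresponding average $\bar p$, within distance $\epsilon$. There are $e^{O(N)}$ possible assignments. Under independent sampling from $\bar p$, each network with that assignment has probability at least $e^{-N^2\Ent(\bar p)}$. So there are at most $e^{N^2\Ent(\bar p)}$ such networks. Letting $N\to\infty$ and then $\epsilon\to0$, compactness and upper semicontinuity give
\[
\limsup_N\frac1{N^2}\log\sum_{g\in\mathcal C}e^{\Phi^N(g)}\le\max\{F(p):p\in\mathcal C\text{ has type shares }\mathbf w\}.
\]
Taking $\mathcal C$ to be the whole space proves that $\zeta^N\to\zeta$. Taking it to be the complement of an open neighborhood of the maximizers makes the right side strictly smaller than $\zeta$, which proves the concentration bound.
\end{proof}

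\end{document}
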